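\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumitem}
\newtheorem{theor}{Theorem}[section]
\newtheorem{cor}[theor]{Corollary}
\newtheorem{lemma}[theor]{Lemma}
\newtheorem{prop}[theor]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theor]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\NN}{\mathscr N}
\newcommand{\HH}{\mathcal H}
\newcommand{\PP}{\mathcal P}
\newcommand{\bb}{\mathfrak b}
\newcommand{\pp}{\mathfrak p}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Rm}{Rm}

\begin{document}
\title[Defects of stable equilibria]{Concentration and quantization of defects for stable equilibria of Landau--de Gennes type functionals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study non-minimizing critical points of Ginzburg--Landau functionals with a manifold of vacua, in any dimension, assuming a logarithmic energy bound and a bound on the Morse index. For a class of vacuum manifolds that contains all spherical space forms of dimension at least three, the energy concentrates on a stationary rectifiable varifold of codimension two, and the solutions converge strongly to a harmonic map elsewhere. If the vacuum manifold is a round projective space $\mathbb P^m(\R)$ with $m\ge3$, the varifold is integral, in units of the cost of one defect. The restriction on $m$ is sharp: the classical Landau--de Gennes model, where $m=2$, has stable equilibria whose energy concentrates in codimension one.
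\end{abstract}
\maketitle

\section{Introduction}

Many phases of condensed matter are described by an order parameter $u\colon\Omega\subseteq\R^n\to\R^d$ whose preferred values form a compact manifold $\NN$, the vacuum manifold. For uniaxial nematic liquid crystals, $\NN$ is the projective plane. For biaxial nematics it is the quotient of $SU(2)$ by the quaternion group, and for the dipole-locked phase of superfluid He-3 it is $\mathbb P^3(\R)$; see \cite{Mer} and \cite[Section 2]{C1}. The simplest free energy for such a phase is
\begin{equation}\label{energy}
 E_\eps(u)=\int_\Omega e_\eps(u),\qquad e_\eps(u):=\frac12|\nabla u|^2+\frac1{\eps^2}f(u),
\end{equation}
where $f\ge0$ vanishes exactly on $\NN$ and $\eps$ is small. Non-contractible loops in $\NN$ give rise to defects of codimension two. If $\lambda$ is the length of the shortest such loop, the cheapest defect costs $\kappa_*|\log\eps|$ per unit area, where
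\[
 \kappa_*:=\lambda^2/4\pi .
\]

The behavior of \emph{minimizers} as $\eps\to0$ is well understood. In the plane, the theory of Bethuel, Brezis and H\'elein \cite{BBH} for $\NN=S^1$ was extended to general vacuum manifolds by Canevari \cite{C1}, and then by Monteil, Rodiac and Van Schaftingen \cite{MRV}. Line defects of three-dimensional Landau--de Gennes minimizers were studied in \cite{C2}, and the $\Gamma$-limit for abelian $\pi_1(\NN)$ was found in \cite{CO}. Recently Canevari, Fu and Wang \cite{CFW1,CFW2} treated minimizers for finite $\pi_1(\NN)$ in dimension $n\ge3$, and obtained stationary varifolds with quantized densities; see \cite{BVV} for $p$-harmonic maps. The results on minimizers all rest on the construction of competitors.

Competitors give no information on metastable states, or on solutions found by min-max methods. For such solutions, the higher-dimensional theory that we know of concerns $\NN=S^1$, where the phase solves a linear equation. There the energy splits into a diffuse part and a stationary rectifiable varifold \cite{LR,BBO}. Pigati and Stern \cite{PS} showed that the varifold need not be integral, because vortices can cluster at distance $\eps^s$ with $0<s<1$. For general $\NN$, Karpukhin and Stern \cite{KS} studied critical points of bounded Morse index and bounded energy, a regime that excludes defects of codimension two.

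In this paper we replace minimality by a bound on the Morse index, in the logarithmic regime. We consider solutions $u_k$, with parameters $\eps_k\to0$, and the measures
\[
 \mu_k:=\frac{e_{\eps_k}(u_k)}{|\log\eps_k|}\,dx .
\]
No boundary condition is imposed. The hypotheses (H1)--(H4) are listed in Section~\ref{s:setting}. The only restrictive one, (H3), is a curvature condition on $\NN$. It holds for all quotients of round spheres of dimension at least three, for their products, and for nearby metrics.

\begin{theor}\label{th:conc}
Let $n\ge3$ and assume \textup{(H1)--(H4)}. Along a subsequence, the following hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\mu_k\rightharpoonup\theta\,\HH^{n-2}\llcorner\Sigma$, where $\Sigma$ is relatively closed in $\Omega$ and $(n-2)$-rectifiable, $\theta$ is bounded below by a positive constant, and the varifold $(\Sigma,\theta)$ is stationary.
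\item There is a finite set $F$, which is empty if the $u_k$ are stable, such that $u_k\to u_0$ strongly in $H^1_{\rm loc}(\Omega\setminus(\Sigma\cup F))$. The limit is a stationary harmonic map into $\NN$, smooth outside a relatively closed $\HH^{n-2}$-null set.
\end{enumerate}
\end{theor}

Thus there is no diffuse energy and no bubbling. Our main result is that, for projective spaces, the limit is quantized.

\begin{theor}\label{th:int}
Let $n\ge3$ and assume \textup{(H1), (H2), (H4)}. Suppose that $\NN$ is isometric to $\mathbb P^m(\R)$ with a metric of constant curvature, and that $m\ge3$. Then $\theta/\kappa_*$ is an integer $\HH^{n-2}$-almost everywhere on $\Sigma$.
\end{theor}

An example is $f(Q)=|Q^2-Q|^2+(\tr Q-1)^2$, on symmetric matrices of order $m+1$. Since stationary one-dimensional varifolds with densities in a discrete subset of $(0,\infty)$ are locally finite networks \cite{AA}, for $n=3$ the set $\Sigma$ in Theorem~\ref{th:int} is locally a finite union of segments. For stable solutions both theorems also cover $n=2$, the setting of \cite{C1}, by adding a variable.

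Theorem~\ref{th:int} is an analogue in codimension two of the integrality theorem of Hutchinson and Tonegawa \cite{HT} for the Allen--Cahn equation. We do not know whether it extends to all spherical space forms, such as $SU(2)$ modulo the quaternion group. It does not extend to $m=2$, where even Theorem~\ref{th:conc} fails.

\begin{theor}\label{th:LdG}
Let $f$ be the Landau--de Gennes potential on $3\times3$ $Q$-tensors, and let $\Omega$ be the unit disk. For small $\eps$ there are uniformly bounded solutions $Q_\eps$, with $E_\eps(Q_\eps)\le C|\log\eps|$, that minimize $E_\eps$ among $H^1$-nearby maps with the same trace. Their normalized energies converge to a positive multiple of the length measure on the circle $|x|=1/2$.
\end{theor}

So minimality cannot be weakened to stability in the analysis of uniaxial nematics, whereas it can be for the manifolds above.

Let us describe the proofs. Wherever a stable solution lifts to the universal cover of $\NN$, its energy satisfies a Hardy-type inequality. This follows from the classical averaging of the second variation \cite{LS,SU,HW}, and its use for compactness goes back to \cite{HoW}. We show that a lifting exists on the set where a maximal function of the potential energy is small. Together with the monotonicity formula, this gives an $\eta$-compactness theorem, in the spirit of \cite{LR,BBO,C2}, without competitors or Hodge decompositions.

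To prove integrality we must exclude clusters of defects. We consider the quantity
\[
 \PP(Q)=\min_L\int_Q\Big\{\frac{2f(u)}{\eps^2}+|\nabla_Lu|^2\Big\},
\]
where $L$ ranges over $(n-2)$-planes. It is superadditive in $Q$, and we show that it is of order one, rather than $|\log\eps|$, at scales $\eps^s$. At most scales and most points, a Pohozaev identity and a Liouville theorem for stable harmonic cylinders show that $\PP$ equals $\kappa_*$ per unit area of a cluster, whatever the cluster contains. By superadditivity, the cluster can then contain only one defect.

The paper is organized as follows. Section~\ref{s:setting} contains the assumptions and the stability inequality. We locate the defects in Section~\ref{s:local}, and prove Theorem~\ref{th:conc} in Section~\ref{s:asym}. Section~\ref{s:straight} describes straight defects, and Section~\ref{s:quant} contains the proof of Theorem~\ref{th:int}. Theorem~\ref{th:LdG} is proved in Section~\ref{s:LdG}.

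\section{Setting of the general problem and preliminaries}\label{s:setting}

Until Section~\ref{s:LdG}, $\Omega$ is an open subset of $\R^n$ and $n\ge3$. A \emph{solution} is a smooth map satisfying
\begin{equation}\label{EL}
 \eps^2\Delta u=Df(u).
\end{equation}
Its second variation is
\[
 \mathcal Q_u(\xi):=\int|\nabla\xi|^2+\eps^{-2}D^2f(u)[\xi,\xi].
\]
The solution is \emph{stable} in an open set if $\mathcal Q_u\ge0$ on fields compactly supported there. Its \emph{Morse index} is the largest dimension of a space of compactly supported fields on which $\mathcal Q_u$ is negative definite.

\medskip
\textbf{Assumptions on the potential and on the solutions.}
\begin{enumerate}[label=(H\arabic*)]
\item $f\colon\R^d\to[0,\infty)$ is smooth, and $\NN:=f^{-1}(0)$ is a compact, connected submanifold without boundary.
\item At each point of $\NN$, $D^2f$ is positive definite on the normal space.
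\item The universal cover $\widetilde\NN$ is compact and carries finitely many smooth vector fields $V_a$ such that, for every tangent vector $X$,
\[
 \sum_a\big\{|\nabla_XV_a|^2-\Rm(V_a,X,X,V_a)\big\}\le-|X|^2 .
\]
\item $\eps_k\to0$, and $u_k$ solves \eqref{EL} with $\eps=\eps_k$. For some $M$, we have $|u_k|\le M$, $E_{\eps_k}(u_k)\le M|\log\eps_k|$, and the Morse index of $u_k$ is at most $M$.
\end{enumerate}
Condition (H3) is a form of the instability criterion in \cite{HW}. On the unit sphere $S^m$, the gradients $V_a$ of the coordinates $y_a$ satisfy $\nabla_XV_a=-y_aX$, and the sum equals $(2-m)|X|^2$. So (H3) holds if $m\ge3$. After rescaling the fields, it is preserved by products and by $C^2$-small changes of the metric.

All solutions below satisfy $|u|\le M$. Hence $|\nabla u|\le C/\eps$ at distance $\eps$ from $\partial\Omega$, and $f(u)$ is comparable to $\dist^2(u,\NN)$. The letters $C,c$ denote positive constants independent of $\eps$. We write $e=e_\eps(u)$, $E(B)=\int_Be$ and $\Lambda=|\log\eps|$. Balls that appear in an estimate are assumed to lie in $\Omega$.

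\subsection{Monotonicity and small-energy regularity}

The stress tensor $T:=e\Id-\nabla u\otimes\nabla u$ is divergence-free. Set
\[
 \Theta(x,r):=r^{2-n}E(B_r(x)),\qquad P(x,r):=r^{2-n}\int_{B_r(x)}\frac{f(u)}{\eps^2}.
\]
Testing $T$ with radial fields gives the monotonicity formula
\begin{equation}\label{mono}
 r\,\partial_r\Theta(x,r)=2P(x,r)+r^{3-n}\int_{\partial B_r(x)}|\partial_ru|^2 .
\end{equation}
Define also
\[
 W(x,r):=P(x,r)+r^{-n}\int_{B_r(x)}|(x'-x)\cdot\nabla u(x')|^2\,dx'.
\]
By \eqref{mono} and Fubini's theorem,
\begin{equation}\label{Wsum}
 \sum_{j\ge1}W(x,2^{-j}r)\le C\,\Theta(x,r).
\end{equation}

We use the standard small-energy regularity theorem. There is $\eta_0>0$ such that, if $r\ge\eps$ and $\Theta(x,2r)\le\eta_0$, then
\begin{equation}\label{epsreg}
 r^2\sup_{B_r(x)}e+r^{4-n}\int_{B_{r/2}(x)}|\nabla^2u|^2\le C .
\end{equation}
Indeed, \eqref{mono} and the gradient bound force $u$ to stay close to $\NN$. There one has $-\Delta e+|\nabla^2u|^2\le Ce^2$, by \cite[Subsection 4.1]{C1}, and the argument of \cite{Sch,CS} applies.

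\subsection{The second variation near the vacuum manifold}

Let $\pi$ be the nearest point projection onto $\NN$, and let $A$ be the second fundamental form of $\NN$. Where $u$ is close to $\NN$, we write $p:=\pi\circ u$ and $\nu:=u-p$. For a field $\xi$ tangent to $\NN$ along $p$, set
\[
 \mathcal I_p(\xi):=\int|\nabla^\NN\xi|^2-\sum_i\Rm(\xi,\partial_ip,\partial_ip,\xi).
\]
A harmonic map $p$ is stable if $\mathcal I_p\ge0$ on compactly supported fields.

\begin{lemma}\label{l:second}
Let $u$ be a solution that is sufficiently close to $\NN$ on an open set $O$. Let $\phi$ be a function and $\xi$ a tangent field along $p$, both Lipschitz and compactly supported in $O$. Then
\begin{gather}
 \int\phi^2\big(|\nabla\nu|^2+\eps^{-2}|\nu|^2\big)\le C\int\phi^2|\nu||\nabla p|^2+|\nu|^2|\nabla\phi|^2,\label{normal}\\
 |\mathcal Q_u(\xi)-\mathcal I_p(\xi)|\le C\int|\nabla\nu|\big(|\xi||\nabla\xi|+|\xi|^2|\nabla p|\big)+\eps^{-2}|\nu|^2|\xi|^2.\label{QI}
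\end{gather}
\end{lemma}
\begin{proof}
For \eqref{normal}, test \eqref{EL} with $\phi^2\nu$. Use that $\partial_ip\cdot\nu=0$, that $\partial_ip\cdot\partial_i\nu=-A(\partial_ip,\partial_ip)\cdot\nu$, and that $Df(u)\cdot\nu\ge c|\nu|^2$ by (H2).

Next, let $\gamma$ be the geodesic of $\NN$ with $\gamma(0)=p$ and $\gamma'(0)=\xi$. Since $f$ and $Df$ vanish on $\NN$, the second derivative of $t\mapsto f(\gamma(t)+\nu)$ is $O(|\nu|^2|\xi|^2)$. By \eqref{EL}, this means
\[
 \eps^{-2}D^2f(u)[\xi,\xi]=-\Delta u\cdot A(\xi,\xi)+O(\eps^{-2}|\nu|^2|\xi|^2).
\]
Integrate by parts and write $\nabla u=\nabla p+\nabla\nu$. The part containing $\nabla\nu$ is an admissible error. The other part is $-\int\sum_iA(\partial_ip,\partial_ip)\cdot A(\xi,\xi)$. Since $|\nabla\xi|^2=|\nabla^\NN\xi|^2+\sum_i|A(\partial_ip,\xi)|^2$, the Gauss equation gives \eqref{QI}.
\end{proof}

\begin{prop}\label{p:hardy}
There is $\delta>0$ with the following property. Suppose that, on an open set $O$, the solution $u$ is stable, $\dist(u,\NN)<\delta$, and $p$ has a continuous lifting $\tilde p\colon O\to\widetilde\NN$. Then
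\[
 \int\phi^2e\le C\int|\nabla\phi|^2\qquad\text{for all Lipschitz $\phi$ compactly supported in $O$.}
\]
\end{prop}
\begin{proof}
Let $\xi_a$ be the projection to $\NN$ of $\phi V_a(\tilde p)$. By (H3) and Young's inequality,
\[
 \sum_a\mathcal I_p(\xi_a)\le-\frac12\int\phi^2|\nabla p|^2+C\int|\nabla\phi|^2 .
\]
By \eqref{normal}, the errors in \eqref{QI} are at most $C\sqrt\delta\int(\phi^2|\nabla p|^2+|\nabla\phi|^2)$. For small $\delta$, stability therefore gives $\int\phi^2|\nabla p|^2\le C\int|\nabla\phi|^2$. The rest of the energy is controlled by \eqref{normal}.
\end{proof}

The number $\delta$ is fixed from now on.

\section{Localizing the defects}\label{s:local}

Throughout this section, (H1)--(H3) hold and $u$ is stable in $\Omega$. We call a point \emph{bad} if $\dist(u,\NN)\ge\delta$ there. Define
\begin{gather*}
 \bb:=\eps^{-2}\,dx\llcorner\{\dist(u,\NN)\ge\delta/2\},\\
 \beta(x,r):=r^{2-n}\bb(B_r(x)),\qquad\beta^*(x,r):=\sup_{\rho\le r}\beta(x,\rho).
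\end{gather*}
We have $\beta\le CP$ and $\beta(x,r)\le C(r/\eps)^2$, and $\beta^*$ is continuous in $x$. By the gradient bound,
\begin{equation}\label{bad}
 \bb(B_{\eps/4}(x))\ge c\,\eps^{n-2}\qquad\text{if $x$ is bad.}
\end{equation}
We fix $K:=1000$.

\subsection{Lifting outside a set of small capacity}

\begin{lemma}\label{l:lift}
There is $\beta_0>0$ such that, if $r\ge\eps$ and $B_{Kr}(x_0)\subseteq\Omega$, the open set
\[
 G:=\{x\in B_r(x_0):\beta^*(x,8r)<\beta_0\}
\]
contains no bad point, and $p$ has a continuous lifting $G\to\widetilde\NN$.
\end{lemma}
\begin{proof}
We may assume $G\ne\emptyset$. In this proof, ``most'' means all but a fraction $C\beta_0$, and $\beta_0$ is small.

Let $B$ be either $B_{2r}(x_0)$ or a ball centered in $G$ with radius in $[\eps/2,r]$, and let $\rho$ be its radius. By \eqref{bad}, the bad points of $B$ are covered by at most $C\beta_0(\rho/\eps)^{n-2}$ balls of radius $\eps$. In particular there are none if $\rho\le\eps$. A triangle with independent, uniformly distributed vertices in $B$ meets a given ball of radius $\eps$ with probability at most $C(\eps/\rho)^{n-2}$. To see this, fix the edge vectors and integrate over translations.

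Hence there is $y_0\in B$ such that, for most pairs $(y,z)\in B^2$, the triangle $[y_0,y,z]$ contains no bad point. Lifting $p$ along the rays from $y_0$ gives a map $\sigma$, defined at most points of $B$, with this property: for most pairs, $\sigma(y)$ and $\sigma(z)$ are the endpoints of a continuous lifting of $p$ along $[y,z]$. We call such a map \emph{coherent} on $B$. If $\rho\le\eps$, we take $\sigma$ to be a continuous lifting on all of $B$.

Let $\sigma,\sigma'$ be coherent on two balls, and let $B'$ be a ball of comparable radius contained in both. Write $\sigma(y)=g(y)\sigma'(y)$, where $g(y)$ is a deck transformation. Then $g(y)=g(z)$ for most pairs in $B'$, and so
\begin{equation}\label{dich}
 \text{$g$ takes a single value at most points of $B'$.}
\end{equation}

Fix a coherent map $\sigma_0$ on $B_{2r}(x_0)$. For $x\in G$ let $B^j(x):=B_{2^{1-j}r}(x)$, for $1\le j\le j_*$, where $j_*$ is the first index for which the radius is at most $\eps$. By \eqref{dich}, we can choose coherent maps $\sigma^x_j$ on $B^j(x)$ such that $\sigma_j^x=\sigma^x_{j-1}$ at most points of $B^j(x)$, starting from $\sigma_0^x:=\sigma_0$. Put $\tilde p(x):=\sigma^x_{j_*}(x)$.

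Let $x,x'\in G$ with $|x-x'|\le\eps/8$. We claim that $\sigma_j^x=\sigma_j^{x'}$ at most points of $\frac12B^j(x)$, with a constant independent of $j$. If this holds for $j-1$, then
\[
 \sigma_j^x=\sigma_{j-1}^x=\sigma_{j-1}^{x'}=\sigma_j^{x'}
\]
on more than half of $\frac12B^j(x)$, and \eqref{dich} gives the claim for $j$. The case $j=1$ is the same. For $j=j_*$ both maps are continuous liftings, so they agree where both are defined. Thus $\tilde p$ is continuous.
\end{proof}

\begin{lemma}\label{l:two}
Let $r\ge\eps$ and $B_{Kr}(x_0)\subseteq\Omega$. If $\phi$ is Lipschitz and compactly supported in $B_{2r}(x_0)$, with $0\le\phi\le1$, then
\begin{equation}\label{A}
 \int\phi^2e\le C\int|\nabla\phi|^2+C\,\bb(B_{Kr}(x_0))\big(1+\Theta(x_0,Kr)\big).
\end{equation}
Moreover,
\begin{align}
 \Theta(x_0,r)&\le C+C\beta(x_0,Kr)\big(1+\Theta(x_0,Kr)\big),\label{A'}\\
 \Theta(x_0,r)&\le C+C\beta(x_0,Kr)\log(2r/\eps).\label{B}
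\end{align}
\end{lemma}
\begin{proof}
Let $G$ be the set of Lemma~\ref{l:lift} for the ball $B_{2r}(x_0)$. (The proof of that lemma only uses the concentric ball ten times as large.) By Vitali's lemma, $B_{2r}(x_0)\setminus G$ is covered by balls $B_{5r_i}(x_i)$, where the $B_{r_i}(x_i)$ are disjoint, $r_i\le16r$ and $\beta(x_i,r_i)\ge\beta_0$. There are finitely many, since $r_i\ge c\eps$, and
\[
 \sum_ir_i^{n-2}\le C\,\bb(B_{18r}(x_0)).
\]
Let $\psi_i$ vanish on $B_{6r_i}(x_i)$, equal $1$ outside $B_{7r_i}(x_i)$, and have gradient at most $1/r_i$. Proposition~\ref{p:hardy}, applied to $\phi\min_i\psi_i$, gives
\begin{equation}\label{cut}
 \int_{\Omega\setminus\bigcup_iB_{7r_i}(x_i)}\phi^2e\le C\int|\nabla\phi|^2+C\,\bb(B_{18r}(x_0)).
\end{equation}
By monotonicity, $E(B_{7r_i}(x_i))\le Cr_i^{n-2}\Theta(x_0,Kr)$. This proves \eqref{A}, and \eqref{A'} follows.

If $x\in B_{7r_i}(x_i)$, then $\beta(x,8r_i)\ge\beta_1:=8^{2-n}\beta_0$. So \eqref{cut} implies
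\begin{equation}\label{cut2}
 E\big(B_r(x_0)\cap\{\beta^*(\cdot,128r)<\beta_1\}\big)\le Cr^{n-2}+C\,\bb(B_{18r}(x_0)).
\end{equation}
The remaining points of $B_r(x_0)$ lie in the sets
\[
 D_t:=\{x\in B_r(x_0):\beta^*(x,t)<\beta_1\le\beta^*(x,2t)\},\qquad t=2^{6-j}r,\quad j\ge0,
\]
which are empty for $t<c\eps$. If $x\in D_t$, then $\bb(B_{2t}(x))\ge\beta_1t^{n-2}$. Hence
\[
 E(D_t\cap B_{t/128}(x))\le C\,\bb(B_{2t}(x)).
\]
Here we use \eqref{cut2} if $t\ge128\eps$, and the bound $e\le C\eps^{-2}$ otherwise. Summing over a maximal $t/128$-separated subset of $D_t$, we get $E(D_t)\le C\bb(B_{Kr}(x_0))$. There are at most $C\log(2r/\eps)$ values of $t$, and \eqref{B} follows.
\end{proof}

\subsection{An $\eta$-compactness theorem}

\begin{lemma}\label{l:growth}
There is $\Theta_0$ such that, if $\eps\le r\le R$ and $\Theta(x,r)\ge\Theta_0$, then $\Theta(x,R)\ge c\log(R/r)$.
\end{lemma}
\begin{proof}
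For large $\Theta_0$, \eqref{A'} gives $\Theta(x,r)\le C\beta(x,Kr)\Theta(x,Kr)$. So either $\Theta(x,Kr)\ge2\Theta(x,r)$ or $\beta(x,Kr)\ge c$. In the second case, $P(x,\rho)\ge c$ for $\rho\in[Kr,2Kr]$. In both cases, \eqref{mono} yields $\Theta(x,K^2r)\ge\Theta(x,r)+c$. Now iterate.
\end{proof}

\begin{lemma}\label{l:b}
For every $M'$ there is $C'$ such that, if $R\ge C'\eps$ and $\Theta(x_0,R)\le M'\log(R/\eps)$, then
\[
 \bb(B_{R/2}(x_0))\le C'\,\frac{E(B_R(x_0))}{\log(R/\eps)} .
\]
\end{lemma}
\begin{proof}
By scaling, assume $R=1$. Let $x\in B_{1/2}(x_0)$ satisfy $\dist(u(x),\NN)\ge\delta/2$, so that $\Theta(x,\eps)\ge c$. Let $H$ be a large number, and suppose that $\beta(x,r)>H\Theta(x,r)/\Lambda$ for all $r\in[\eps,1/2]$. By \eqref{mono},
\[
 r\,\partial_r\log\Theta(x,r)\ge cH/\Lambda
\]
in this range. Hence $\Theta(x,\eps^{2/3})\ge ce^{cH}\ge\Theta_0$. Lemma~\ref{l:growth} then gives $\Theta(x,\eps^{1/3})\ge c\Lambda$, and the differential inequality gives $\Theta(x,1/2)\ge c\Lambda e^{cH}$. This contradicts the hypothesis if $H$ is large in terms of $M'$.

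So each such $x$ is the center of a ball $B\subseteq B_1(x_0)$ with $\bb(B)\le HE(B)/\Lambda$. We conclude by Besicovitch's covering theorem, as in \cite{BBO}.
\end{proof}

\begin{prop}\label{p:eta}
There are $\eta,\Theta_*>0$ such that, for $R\ge\eps$,
\[
 \Theta(x_0,R)\le\eta\log(R/\eps)\qquad\text{implies}\qquad\Theta(x_0,R/2)\le\Theta_* .
\]
\end{prop}
\begin{proof}
We may assume that $R=1$, $x_0=0$, and $\eps$ is small. For $x\in B_{3/4}$ and $r\le1/4$ we have $\Theta(x,r)\le C\eta\Lambda$. If $\eta$ is small, Lemma~\ref{l:growth} shows that $\Theta(x,r)<\Theta_0$ for $r\le\sqrt\eps$. If instead $\sqrt\eps\le r\le1/(8K)$, Lemma~\ref{l:b} with $M'=1$ gives $\beta(x,Kr)\le C\eta$. By \eqref{A'}, in both cases
\[
 \Theta(x,r)\le C+C\eta\,\Theta(x,Kr).
\]
Let $\Xi<\infty$ be the supremum of $\Theta(x,r)$ over all balls with $B_{10Kr}(x)\subseteq B_{3/4}$. For such a ball, $B_{Kr}(x)$ is covered by a bounded number of balls of radius $r/2$ that belong to the same family. Hence $\Xi\le C+C\eta\,\Xi$. For small $\eta$ this gives $\Xi\le C$, and we conclude by covering $B_{1/2}$.
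\end{proof}

\subsection{The defect set}

Put $\Theta_1:=\Theta_*+1$. For a large constant $D$, define the \emph{defect set} of $u$ by
\[
 Z:=\{x:\Theta(x,D\eps)\ge\Theta_1\}.
\]
This definition commutes with translations, rotations and dilations.

\begin{prop}\label{p:Z}
If $D$ is large enough and $B_{Kr}(x)\subseteq\Omega$, then:
\begin{enumerate}[label=\textup{(Z\arabic*)}]
\item if $x\in Z$ and $r\ge C\eps$, then $\Theta(x,r)\ge\eta\log(r/\eps)$ and $\beta(x,r)\ge c$;
\item if $\dist(x,Z)\ge8r$, then $\Theta(x,r)\le C$.
\end{enumerate}
\end{prop}
\begin{proof}
The first inequality in (Z1) follows from Proposition~\ref{p:eta} and monotonicity. The second then follows from \eqref{B}, applied with radius $r/K$.

For (Z2), we may assume $r\ge D\eps$, since $e\le C\eps^{-2}$. Let $\rho\ge D\eps$, and suppose that $\Theta(x'',\rho/2)<\Theta_1$ for all $x''\in B_{2\rho}(x')$. Then $\Theta(x',2\rho)\le C\Theta_1\le\eta\log(2\rho/\eps)$ if $D$ is large, so $\Theta(x',\rho)<\Theta_1$. In other words, if $\Theta(x',\rho)\ge\Theta_1$, there is $x''\in B_{2\rho}(x')$ with $\Theta(x'',\rho/2)\ge\Theta_1$. If $\Theta(x,r)\ge\Theta_1$, we iterate this statement starting from $\rho=2^jD\eps\in[r,2r)$. We reach a point of $Z$ at distance less than $8r$ from $x$.
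\end{proof}

\begin{cor}\label{c:Z}
Assume in addition that $E(\Omega)\le M\Lambda$ and $U\Subset\Omega$, and that $\eps$ is small. Then $\bb(U)\le C$, and $\beta(x,r)\le C$ for $x\in U$ and $\eps^{3/4}\le r\le c$. For $\eps\le r\le c$, every $r$-separated subset of $Z\cap U$ has at most $Cr^{2-n}$ points, and
\begin{equation}\label{shell}
\begin{aligned}
 E(U\cap\{\dist(\cdot,Z)>r\})&\le C\log(2/r),\\
 E(U\cap\{\dist(\cdot,Z)\le r\})&\le C\log(2r/\eps).
\end{aligned}
\end{equation}
\end{cor}
\begin{proof}
The bounds on $\bb$ and $\beta$ follow from Lemma~\ref{l:b} and monotonicity. The bound on separated sets then follows from (Z1). By (Z2), each shell $U\cap\{r<\dist(\cdot,Z)\le2r\}$ carries bounded energy. So does $U\cap\{\dist(\cdot,Z)\le\eps\}$, because $e\le C\eps^{-2}$. Summing over dyadic shells gives \eqref{shell}.
\end{proof}

\section{Asymptotic analysis of the solutions}\label{s:asym}

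We first treat bounded energies, by the capacity argument of \cite{HoW}; compare also \cite{KS}.

\begin{lemma}\label{l:bounded}
Let $u_k$ be stable solutions in $\Omega$, with $\eps_k\to0$ and locally bounded energies. Along a subsequence, $u_k\to u_0$ in $H^1_{\rm loc}$ and $e_{\eps_k}(u_k)\to\frac12|\nabla u_0|^2$ in $L^1_{\rm loc}$, where $u_0$ is a stationary harmonic map into $\NN$. The set
\[
 S:=\Big\{x:\lim_{r\to0}r^{2-n}\int_{B_r(x)}\tfrac12|\nabla u_0|^2\ge\eta_0\Big\}
\]
is relatively closed and $\HH^{n-2}$-null. In $\Omega\setminus S$, the map $u_0$ is smooth and stable, the convergence is locally uniform, and the energy densities are locally bounded.
\end{lemma}
\begin{proof}
Let $\mathfrak m$ be a weak limit of the measures $e_{\eps_k}(u_k)\,dx$, and let $S$ be the set where $\lim_{r\to0}r^{2-n}\mathfrak m(B_r(x))\ge\eta_0$. By monotonicity, $S$ is relatively closed, and $\HH^{n-2}\llcorner S\le C\mathfrak m$.

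Outside $S$, \eqref{epsreg} gives local bounds on the energy density and in $H^2$. So $u_k\to u_0$ there, locally uniformly and in $H^1_{\rm loc}$. By \eqref{normal}, $\nabla\nu_k$ and $\nu_k/\eps_k$ tend to zero in $L^2_{\rm loc}(\Omega\setminus S)$. The tangential part of $Df(u_k)$ is $O(|\nu_k|^2)$, so $u_0$ is a locally Lipschitz harmonic map in $\Omega\setminus S$, hence smooth. It is stable there: apply \eqref{QI} to the projection of a given field onto $T_{p_k}\NN$.

By Lemma~\ref{l:b}, $\bb_k\to0$ locally. Passing to the limit in \eqref{A}, we get
\[
 \int\phi^2\,d\mathfrak m\le C\int|\nabla\phi|^2
\]
for $0\le\phi\le1$ supported in a small ball. Compact sets of finite $\HH^{n-2}$ measure have zero capacity, so $\mathfrak m(S)=0$. This proves that the convergence is strong and that $\HH^{n-2}(S)=0$. Since $S$ has zero capacity, the harmonic map equation holds across it. Stationarity follows by passing to the limit in $\operatorname{div}T=0$.
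\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:conc}]
Pass to a subsequence such that $\mu_k\rightharpoonup\mu$. We may also assume that, on each rational ball, $u_k$ is either stable for all large $k$ or unstable for all large $k$. Let $F$ be the set of points that lie in no ball of the first kind. Fields with disjoint supports are $\mathcal Q_u$-orthogonal, so $F$ has at most $M$ points. By monotonicity, $\mu(B_r(x))\le Cr^{n-2}$ locally, and so $\mu(F)=0$.

Let $\Sigma$ be the support of $\mu$. Suppose that $x\notin F$ and $\mu(\overline{B_r}(x))<\eta r^{n-2}$ for some small $r$. By Proposition~\ref{p:eta}, the energy is bounded in $B_{r/2}(x)$, so $x\notin\Sigma$. Thus the $(n-2)$-density of $\mu$ is bounded below on $\Sigma\setminus F$. It also follows that the energy is locally bounded outside $\Sigma\cup F$, and Lemma~\ref{l:bounded} gives (ii).

Along a further subsequence, $T_k/\Lambda_k\rightharpoonup\mathsf A\mu$. Here $\mathsf A$ is a bounded field of symmetric matrices with $\mathsf A\le\Id$, $\tr\mathsf A\ge n-2$ and $\operatorname{div}(\mathsf A\mu)=0$. By a theorem of Ambrosio and Soner \cite[Theorem 3.8]{AS}, these properties and the positivity of the density imply that $\mu$ is rectifiable and that $\mathsf A$ is the projection onto its tangent plane. This proves (i).
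\end{proof}

We record two consequences of the proof. If $\Pi_x^\perp$ is the projection onto the normal plane of $\Sigma$ at $x$, then
\begin{equation}\label{normalplane}
 \Lambda_k^{-1}\,\nabla u_k\otimes\nabla u_k\,dx\rightharpoonup\Pi^\perp_x\,\mu .
\end{equation}
Moreover, if the $u_k$ are stable, Proposition~\ref{p:Z} shows that their defect sets $Z_k$ converge to $\Sigma$, locally in the Hausdorff sense.

\section{The behavior of solutions near a straight defect}\label{s:straight}

In this section and the next, $\NN$ is isometric to $\mathbb P^m(\R)$ with constant curvature, and $m\ge3$. After multiplying $u$ by a constant, we assume that the curvature is $1$. Then $\kappa_*=\pi/4$.

\subsection{Stable harmonic cylinders}

Let $\mathcal C:=\R\times\R/2\pi\mathbb Z$, with coordinates $(t,\alpha)$.

\begin{prop}\label{p:liouville}
Let $v\colon\mathcal C\to\NN$ be a smooth, stable harmonic map whose energy on $\{t_0<t<t_0+1\}$ is bounded independently of $t_0$. Then either $v$ is constant, or $v$ is independent of $t$ and parametrizes a shortest non-contractible geodesic.
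\end{prop}
\begin{proof}
Assume that $v$ is not constant. Its Hopf differential is a bounded holomorphic function on $\mathcal C$, hence constant. So there is $b\in\R^2$ such that
\[
 \partial_iv\cdot\partial_jv+b_ib_j=\varrho^2\delta_{ij}
\]
for some function $\varrho\ge0$. Thus $w:=(v,\,b_1t+b_2\alpha)$ is a conformal harmonic map into $\NN\times\R$. Its last component is only defined up to a constant, which does not matter. It is stable for the energy, and it is an immersion except possibly, when $b=0$, at isolated points.

\emph{Step 1: $w$ is stable for the area.} We use the comparison between energy and area of Ejiri and Micallef \cite{EM}. Let $X$ be a normal field, compactly supported in $\{\varrho>0\}$, and let $\dot g$ be the corresponding variation of the induced metric. The equation
\[
 \text{traceless part of }\big\{\dot g+\varrho^2(\nabla\zeta+\nabla\zeta^T)\big\}=0
\]
for a vector field $\zeta$ on $\mathcal C$ is a Cauchy--Riemann equation with compactly supported datum. It has a bounded solution, given by convolution with $\frac1{2\pi}\coth\frac{t+i\alpha}2$.

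Let $\chi$ be a cut-off function equal to $1$ near $0$, and let $\Phi_s$ be the flow of $\chi(t/R)\zeta$. Set $w_s:=\exp_w(sX)\circ\Phi_s$. The area of $w_s$ does not depend on $\Phi_s$. If $g_s$ is the induced metric, the energy minus the area is $\int(\frac12\tr g_s-\sqrt{\det g_s})$. Its second derivative at $s=0$ equals $\frac12\int\varrho^{-2}|h|^2$, where $h$ is the traceless part of $\partial_sg_s|_{s=0}$. By the choice of $\zeta$, this is at most $CR^{-2}\int_{|t|\le CR}\varrho^2$, which tends to zero as $R\to\infty$. Hence the second variation of area is non-negative:
\[
 \int\mathfrak q(X)\,d\mathrm{vol}\ge0,\qquad
 \mathfrak q(X):=|\nabla^\perp X|^2-|\langle\mathrm{II},X\rangle|^2-\sum_i\Rm(X,e_i,e_i,X).
\]
Here $e_1,e_2$ is an orthonormal tangent frame and $\mathrm{II}$ is the second fundamental form of $w$.

\emph{Step 2: averaging over test fields.} Lift $v$ locally to $S^m$, and let $V_0,\dots,V_m$ be the gradients of the coordinates $y_a$. Let $\mathbf e$ be the unit vector of the factor $\R$. Set
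\[
 \tau:=|\mathbf e^\top|^2=|b|^2/\varrho^2\in[0,1],\qquad\sigma:=\varrho^2-|b|^2\ge0,
\]
so that $|\nabla v|^2=|b|^2+2\sigma$. Let $Y$ range over $V_0,\dots,V_m,\mathbf e$. Then $\sum_YY\otimes Y=\Id$ and $\sum_ay_aV_a=0$. We also have
\[
 \nabla^\perp_{e_i}Y^\perp=(\nabla_{e_i}Y)^\perp-\mathrm{II}(e_i,Y^\top),\qquad
 (\nabla_{e_i}V_a)^\perp=y_a\langle e_i,\mathbf e\rangle\mathbf e^\perp .
\]
It follows that
\begin{gather*}
 \sum_Y|Y^\perp|^2=m-1,\qquad\sum_Y\big(|\nabla^\perp Y^\perp|^2-|\langle\mathrm{II},Y^\perp\rangle|^2\big)=\tau(1-\tau),\\
 \sum_{Y,i}\Rm(Y^\perp,e_i,e_i,Y^\perp)=(2-\tau)(m-2+\tau)-\tau(1-\tau).
\end{gather*}

Let $\phi$ be compactly supported in $t$. We take $\phi$ periodic in $\alpha$ if the loops $v(t,\cdot)$ are contractible, and antiperiodic otherwise. Then the fields $\phi V_a^\perp$ are well defined on $\mathcal C$. Since $\mathbf e$ is parallel, $\mathbf e^\perp$ is a Jacobi field, and so $\int\mathfrak q(\phi\,\mathbf e^\perp)\,d\mathrm{vol}=\int(1-\tau)|\nabla\phi|^2$. We subtract this term from the sum over $Y$, and use $\varrho^2(1-\tau)=\sigma$ and $\varrho^2(2-\tau)=|b|^2+2\sigma$. In the flat metric of $\mathcal C$, Step 1 gives
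\begin{equation}\label{cyl}
 0\le\int_{\mathcal C}(m-2+\tau)\big(|\nabla\phi|^2-|b|^2\phi^2\big)-2(m-2)\sigma\phi^2 .
\end{equation}
The zeros of $\varrho$ have zero capacity, so $\phi$ need not vanish near them.

\emph{Step 3: conclusion.} In the contractible case, take $\phi=\chi(t/R)$ and let $R\to\infty$. We get $b=0$ and $\sigma=0$, so $v$ is constant, contrary to our assumption.

In the other case, add the inequalities \eqref{cyl} for $\phi=\chi(t/R)\cos(\alpha/2)$ and $\phi=\chi(t/R)\sin(\alpha/2)$. Put $\gamma:=\frac14-|b|^2$, and denote averages in $\alpha$ by a bar. We obtain
\[
 \int_\R H(t)\chi(t/R)^2\,dt\ge-C/R,\qquad H:=(m-2+\bar\tau)\gamma-2(m-2)\bar\sigma .
\]
Each loop $v(t,\cdot)$ has length at least $\pi$, so
\[
 \tfrac14\le\overline{|\partial_\alpha v|^2}\le|b|^2+\bar\sigma ,
\]
that is, $\bar\sigma\ge\gamma$. If $\gamma>0$, then $\bar\tau<1$ and $H\le(\bar\tau-(m-2))\gamma<0$, because $m\ge3$. If $\gamma\le0$, then $H\le0$, with equality only if $\gamma=\bar\sigma=0$. Letting $R\to\infty$, we find $H\equiv0$. Hence $|\nabla v|^2\equiv\frac14$, which forces $\partial_tv=0$ and $|\partial_\alpha v|=\frac12$.
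\end{proof}

\subsection{A Pohozaev identity}

From now on, a \emph{plane} is a linear subspace of $\R^n$ of dimension $n-2$. Given a plane $L$, we write $x=(z,y)\in L^\perp\times L$. For a solution $u$ and a cube $Q$, define
\[
 \pp_L:=\Big(\frac{2f(u)}{\eps^2}+|\nabla_Lu|^2\Big)dx,\qquad\PP(Q):=\min_L\pp_L(Q).
\]
The density of $\pp_L$ is the trace of $T$ on $L^\perp$, and $\pp_L\ge c\,\bb$.

In this subsection, the $u_k$ are stable solutions on balls that exhaust $\R^n$. We assume that $\eps_k\to0$ and that $E(B_R)\le C_R\Lambda_k$ for every $R$. Quantities such as $\pp_L$ and $\PP$ refer to $u_k$.

\begin{defn}
The sequence is \emph{straight} along a plane $L$ if the following hold.
\begin{enumerate}[label=(S\arabic*)]
\item $Z_k\to L$ locally in the Hausdorff sense. In $\R^n\setminus L$, the conclusions of Lemma~\ref{l:bounded} hold with $S=\emptyset$, and the limit is $v(z/|z|)$, where $v$ is a shortest non-contractible geodesic.
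\item There are planes $L_k$ such that $\pp_{L_k}\rightharpoonup\kappa_*\HH^{n-2}\llcorner L$.
\item For any planes $L_k'$ and any open set $O$, $\liminf_k\pp_{L_k'}(O)\ge\kappa_*\HH^{n-2}(L\cap O)$.
\end{enumerate}
\end{defn}

\begin{prop}\label{p:straight}
Assume that $0\in Z_k$. Let $L_k$ be planes. Let $\mathscr F_k$ be finite families of non-overlapping cubes of side $h_k$, each within distance $Ch_k$ of $Z_k$, where $h_k^2\Lambda_k\to0$. Suppose that, for every $R$:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\pp_{L_k}(B_R)$ is bounded;
\item there are points $x_k\in B_1$ such that $\int_{B_R}|(x-x_k)\cdot\nabla u_k|^2$ is bounded;
\item setting $\mathfrak d(Q):=\pp_{L_k}(Q)-\PP(Q)$, we have
\[
 \pp_{L_k}\Big(B_R\setminus\bigcup\mathscr F_k\Big)+\sum_{Q\in\mathscr F_k,\ Q\subseteq B_R}\mathfrak d(Q)\to0 .
\]
\end{enumerate}
Then a subsequence is straight.
\end{prop}
\begin{proof}
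Along a subsequence, $L_k\to L$. After rotations that tend to the identity, we may assume $L_k=L$.

\emph{Step 1: the limit map.} Apply Theorem~\ref{th:conc}. By (Z1), $0\in\Sigma$. By (a) and \eqref{normalplane}, the tangent plane to $\Sigma$ is $L$ almost everywhere. Fix $R$ and write $x_k=(z_k,y_k)$. By (a) and (b),
\begin{equation}\label{height}
 \int_{B_R}|(z-z_k)\cdot\nabla_zu_k|^2\le C_R .
\end{equation}
By \eqref{normalplane}, $\Sigma\cap B_R$ lies in $\{z=z_\infty\}$ for any limit point $z_\infty$ of $z_k$. Since $0\in\Sigma$, we get $z_k\to0$ and $\Sigma\subseteq L$. A non-zero stationary varifold carried by $L$ has constant density, so $\Sigma=L$.

Outside $L$, Lemma~\ref{l:bounded} gives a limit map $v$. By (c), $\pp_L\to0$ locally outside $L$, so $v$ does not depend on $y$. This implies $S=\emptyset$. Testing with $\xi(z)\chi(y/R)$ and letting $R\to\infty$, we see that $v$ is stable as a map on $L^\perp\setminus\{0\}$. By (Z2), its energy on dyadic annuli is bounded. By conformal invariance, Proposition~\ref{p:liouville} applies. Therefore $v$ is $0$-homogeneous and
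\[
 \frac12|\nabla v|^2=\frac{\kappa}{2\pi|z|^2},\qquad\text{with }\kappa\in\{0,\kappa_*\}.
\]

\emph{Step 2: the identity.} Let $\chi\in C^\infty_c(L)$, and let $\psi$ be a cut-off function equal to $1$ near $0$. Put $r:=|z-z_k|$, where $z_k$ corresponds to a large radius $R$. Testing $T$ with the field $\chi(y)\psi(r)(z-z_k)$ gives
\begin{equation}\label{poh}
\begin{aligned}
 \int\chi\psi\,d\pp_L={}&-\int\chi\,r\psi'(r)\big(e-|\partial_ru_k|^2\big)\\
 &+\sum_j\int\psi\,\partial_{y_j}\chi\;\big((z-z_k)\cdot\nabla_zu_k\big)\cdot\partial_{y_j}u_k .
\end{aligned}
\end{equation}
By Step 1, the first term on the right tends to $\kappa\int_L\chi$. We claim that the second tends to zero. Outside the cubes of $\mathscr F_k$, this follows from \eqref{height}, (c) and the Cauchy--Schwarz inequality.

For $Q\in\mathscr F_k$, consider the non-negative quadratic form $\mathbf K_Q:=\int_Q\nabla u_k\otimes\nabla u_k$. Let $e_1,\dots,e_{n-2}$ be the coordinate basis of $L$, and let $\zeta\in L^\perp$. If we replace $e_j$ by $e_j+t\zeta$, we get a basis of another plane, whose Gram matrix is at least $\Id$. The trace of $\mathbf K_Q$ on that plane is thus at most
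\[
 \tr_L\mathbf K_Q+2t\,\mathbf K_Q(\zeta,e_j)+t^2\mathbf K_Q(\zeta,\zeta).
\]
By the definition of $\PP$, this trace is at least $\tr_L\mathbf K_Q-\mathfrak d(Q)$. Since $t$ is arbitrary,
\begin{equation}\label{schur}
 \mathbf K_Q(\zeta,e_j)^2\le\mathfrak d(Q)\,\mathbf K_Q(\zeta,\zeta).
\end{equation}

In the last term of \eqref{poh}, replace $\psi\,\partial_{y_j}\chi$ and $z-z_k$, on each cube $Q$, by their values at its center. Call $\zeta_Q$ the value of $z-z_k$. By (a), the total error is at most $Ch_k\sqrt{\Lambda_k}$, which tends to zero. By \eqref{height},
\[
 \sum_Q\mathbf K_Q(\zeta_Q,\zeta_Q)\le C+Ch_k^2\Lambda_k\le C .
\]
By \eqref{schur}, the remaining sum is at most $C(\sum_Q\mathfrak d(Q))^{1/2}$, which tends to zero by (c). This proves the claim.

\emph{Step 3: conclusion.} Any limit of $\pp_L$ is carried by $L$, so \eqref{poh} gives $\pp_L\rightharpoonup\kappa\HH^{n-2}\llcorner L$. By (Z1), $\pp_L(B_1)\ge c\,\bb(B_1)\ge c$. Hence $\kappa=\kappa_*$, and (S1) and (S2) hold. Finally, for $O'\Subset O$, hypothesis (c) gives
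\[
 \pp_{L_k'}(O)\ge\sum_{Q\in\mathscr F_k,\ Q\subseteq O}\PP(Q)\ge\pp_L(O')-o(1).
\]
This implies (S3).
\end{proof}

\section{Quantization of the energy}\label{s:quant}

\subsection{Defects are straight at most scales}

Let $u_k$ satisfy (H4) and be stable in $\Omega$. Fix $U\Subset\Omega$ and $0<s<s'<1$. We often omit the index $k$. Let $I$ be the set of integers $i$ with $\eps^{s'}\le2^{-i}\le\eps^s$. For $i\in I$, let $X_i$ be a maximal $2^{-i}$-separated subset of $Z\cap U$. To each \emph{pair} $(i,x)$, with $i\in I$ and $x\in X_i$, we attach the weight $2^{-i(n-2)}/\Lambda$ and the rescaled map
\[
 u^{i,x}(x'):=u(x+2^{-i}x').
\]
By Corollary~\ref{c:Z}, the total weight is bounded. The map $u^{i,x}$ is a stable solution with parameter $2^i\eps\le\eps^{1-s'}$. By monotonicity, its energy in $B_R$ is at most $C_R|\log(2^i\eps)|$.

\begin{prop}\label{p:typical}
Let $\gamma>0$. For each large $k$ there is a set of \emph{exceptional} pairs, of total weight at most $\gamma$, with the following property. If $(i_k,x_k)$ are not exceptional, for infinitely many $k$, then a subsequence of $u_k^{i_k,x_k}$ is straight.
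\end{prop}
\begin{proof}
Consider the dyadic grid translated by a vector $a\in[0,1]^n$. Let $\mathscr Q_j$ be the family of its cubes $Q$ of side $2^{-j}$ such that $3Q$ meets $Z\cap U$, and set
\[
 \PP_j:=\sum_{Q\in\mathscr Q_j}\PP(Q).
\]
The parent of a cube in $\mathscr Q_{j+1}$ is in $\mathscr Q_j$, and $\PP$ is superadditive. Hence $\PP_j$ is non-increasing in $j$.

\emph{Step 1: $\PP_j\le C$ if $2^{-j}\le\eps^{s/2}$, uniformly in $a$.} We use the cone-splitting principle, as in \cite{NV}. Let $\ell=2^{-j}\in[\eps^{s/2},\eps^{s/4}]$ and $Q\in\mathscr Q_j$. Let $B$ be a ball of radius $\ell$ centered in $3Q\cap Z\cap U$. By (Z1), $\bb(B)\ge c\ell^{n-2}$. By Corollary~\ref{c:Z}, for fixed $\sigma>0$ the $\sigma\ell$-neighborhood of an affine subspace of dimension at most $n-3$ carries $\bb$-mass at most $C\sigma\ell^{n-2}$ in $B$.

On half of the $\bb$-mass of $B$, the function $W(\cdot,C\ell)$ is at most twice its $\bb$-average on $B$. If $\sigma$ is small, we can therefore choose points $x_0,\dots,x_{n-2}$ in this half, each at distance at least $\sigma\ell$ from the affine span of the previous ones. Let $L$ be the plane spanned by the vectors $x_l-x_0$. Since $x_l-x_0=(x-x_0)-(x-x_l)$, we have
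\[
 |\nabla_Lu(x)|^2\le C\ell^{-2}\sum_l|(x-x_l)\cdot\nabla u(x)|^2 .
\]
Hence
\[
 \PP(Q)\le C\ell^{n-2}\sum_lW(x_l,C\ell)\le C\int_BW(\cdot,C\ell)\,d\bb .
\]
Sum over $Q$, and over the values of $j$ under consideration. By \eqref{Wsum} and Corollary~\ref{c:Z}, we get $\sum_j\PP_j\le C\Lambda$. There are at least $cs\Lambda$ such values, and $\PP_j$ is non-increasing. The claim follows.

\emph{Step 2: pinching.} Let $J:=\lfloor\sqrt\Lambda\rfloor$. By Step 1, the following sum telescopes to a small quantity:
\begin{equation}\label{pinch}
 \sum_{i\in I}(\PP_{i-J}-\PP_{i+J})\le C\sqrt\Lambda .
\end{equation}
For $\hat Q\in\mathscr Q_{i-J}$, let $L(\hat Q)$ be a plane that attains $\PP(\hat Q)$. The term of index $i$ in \eqref{pinch} equals
\begin{equation}\label{split}
 \sum_{\hat Q\in\mathscr Q_{i-J}}\Big\{\pp_{L(\hat Q)}\Big(\hat Q\setminus\bigcup\mathscr Q_{i+J}\Big)
 +\sum_{Q\in\mathscr Q_{i+J},\ Q\subseteq\hat Q}\big(\pp_{L(\hat Q)}(Q)-\PP(Q)\big)\Big\}.
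\end{equation}

Given a pair $(i,x)$, let $\hat Q\in\mathscr Q_{i-J}$ be the cube that contains $x$. Declare the pair exceptional if $\dist(x,\partial\hat Q)\le2^{J/2}2^{-i}$. For uniformly distributed $a$, this has probability $O(2^{-J/2})$. So we can fix $a$ such that these pairs have total weight $o(1)$.

For each remaining pair, consider the map $u^{i,x}$, the plane $L(\hat Q)$, and the rescaled cubes of $\mathscr Q_{i+J}$, whose side is $2^{-J}$. Let $R\le2^{J/2}$ be a positive integer. The balls $B_{R2^{-i}}(x)$, $x\in X_i$, have overlap at most $C_R$. We estimate the weighted sum, over these pairs, of each quantity in Proposition~\ref{p:straight}.
\begin{itemize}
\item For (a), the sum is at most $C_R\Lambda^{-1}\sum_{i\in I}\PP_{i-J}\le C_R$.
\item For (c), the sum is at most $C_R\Lambda^{-1/2}$, by \eqref{pinch} and \eqref{split}.
\item For (b), choose the center in $B_{2^{-i}}(x)$ so that $W(\cdot,(R+1)2^{-i})$ is at most its $\bb$-average on that ball. By (Z1), \eqref{Wsum} and Corollary~\ref{c:Z}, the sum is at most $C_R$.
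\end{itemize}
Declare a pair exceptional also if, for some $R$, one of these three quantities exceeds $2^{R+3}/\gamma$ times the corresponding bound. By Chebyshev's inequality, the exceptional pairs have total weight at most $\gamma$ for large $k$. Every sequence of non-exceptional pairs satisfies the hypotheses of Proposition~\ref{p:straight}.
\end{proof}

\subsection{Straight defects have multiplicity one}

\begin{prop}\label{p:upper}
Let $u_k$ satisfy \textup{(H4)} and be stable in $\Omega$. Suppose that $\mu_k\rightharpoonup\mu$, and that $\pp_{L_k}\rightharpoonup\pp$ for some planes $L_k$ and some Radon measure $\pp$. Then $\mu\le\pp$.
\end{prop}
\begin{proof}
Take open sets $O\Subset U\Subset O'\Subset\Omega$, and fix $s,s',\gamma$ and $R$. Let $\mathcal S_i$ be the restriction of $e\,dx$ to the shell $\{2^{-i-1}<\dist(\cdot,Z)\le2^{-i}\}$. By \eqref{shell},
\begin{equation}\label{shells}
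 E(O)\le\sum_{i\in I}\mathcal S_i(O)+C(s+1-s')\Lambda+C,
\end{equation}
with $C$ independent of $s$ and $s'$.

Let $i\in I$ and $\ell=2^{-i}$. Suppose that $B_{R\ell}(x')$ meets the part of the shell that lies in $O$. Then there is $x\in X_i$ within distance $(R+2)\ell$ of $x'$. By (Z2), we always have $\mathcal S_i(B_{R\ell}(x'))\le C_R\ell^{n-2}$. If $(i,x)$ is not exceptional, we claim that
\begin{equation}\label{local}
 \mathcal S_i(B_{R\ell}(x'))\le\log2\cdot\pp_{L_k}(B_{(R+3)\ell}(x'))+o(1)\,\ell^{n-2},
\end{equation}
where $o(1)\to0$ as $k\to\infty$, uniformly in $i,x,x'$.

If not, rescale and extract a straight sequence. In the limit, the shell $\{\frac12\le|z|\le1\}$ carries energy $\kappa_*\log2$ per unit area of $L$. So, by (S1), the rescaled left-hand side is at most $\kappa_*\log2\cdot\HH^{n-2}(L\cap B_{R+2}(x'))$ in the limit, where $x'$ now denotes the limit center. Together with (S3), this contradicts the failure of \eqref{local}.

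Integrate these bounds over $x'$, divide by $|B_{R\ell}|$, and sum over $i\in I$. Since $\#I\cdot\log2\le\Lambda+1$, we obtain
\[
 \sum_{i\in I}\mathcal S_i(O)\le(\Lambda+1)(1+3/R)^n\,\pp_{L_k}(O')+(C_R\gamma+o(1))\Lambda .
\]
Insert this in \eqref{shells} and divide by $\Lambda$. Let $k\to\infty$, then $\gamma\to0$, then $R\to\infty$, and finally $s\to0$ and $s'\to1$. We get $\mu(O)\le\pp(\overline{O'})$, which implies the result.
\end{proof}

\begin{cor}\label{c:one}
If a sequence is straight along $L$, then $\mu_k\rightharpoonup\kappa_*\HH^{n-2}\llcorner L$.
\end{cor}
\begin{proof}
The upper bound follows from (S2) and Proposition~\ref{p:upper}. For the lower bound we use the planar estimate \cite[Proposition B]{CO}: a map on a disk, with a fixed non-contractible boundary datum in $\NN$, has energy at least $\kappa_*|\log\eps|-C$. (We may modify $f$ outside a large ball to meet the growth condition of \cite{CO}.)

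By (S1), on the circles $\{|z|=r\}\times\{y\}$ the maps $u_k$ converge uniformly to $v$ and have bounded energy density, locally uniformly in $y$. So we can interpolate between $u_k$ and $v$ in the annulus $r<|z|<2r$, at bounded cost, by the map
\[
 \pi\big((1-t)p_k+tv\big)+(1-t)\nu_k,\qquad t=|z|/r-1 .
\]
Hence each disk $\{|z|<r\}\times\{y\}$ carries energy at least $\kappa_*\Lambda_k-C$. Integrate over $y$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:int}}

Take a point of $\Sigma\setminus F$ at which the limit measure has an approximate tangent plane $L$, with multiplicity $\theta$. Rescale around this point by factors that tend to zero slowly enough. A diagonal argument gives stable solutions, still called $u_k$, on balls that exhaust $\R^n$, such that
\[
 \mu_k\rightharpoonup\theta\,\HH^{n-2}\llcorner L .
\]
Then $Z_k\to L$. By \eqref{normalplane}, $\int|\nabla_yu_k|^2=o(\Lambda_k)$ on bounded sets.

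\emph{Step 1: the energy of the slices.} Let $\psi(z)$ be a cut-off function, equal to $1$ for $|z|\le1$ and supported in $\{|z|<2\}$. Put
\[
 g_k(y):=\Lambda_k^{-1}\int\psi(z)\,e(z,y)\,dz .
\]
The equation $\operatorname{div}T=0$ gives
\[
 \Lambda_k\,\partial_{y_j}g_k=\sum_l\partial_{y_l}\int\psi\,\partial_{y_l}u_k\cdot\partial_{y_j}u_k\,dz-\int(\nabla\psi\cdot\nabla_zu_k)\cdot\partial_{y_j}u_k\,dz .
\]
So $\nabla g_k=\operatorname{div}F_k+G_k$, where $F_k,G_k\to0$ in $L^1_{\rm loc}$. By Allard's strong constancy lemma \cite{All}, a non-negative sequence with this property that is bounded in $L^1_{\rm loc}$ is precompact in $L^1_{\rm loc}$. Hence $g_k\to\theta$ in $L^1_{\rm loc}(L)$.

\emph{Step 2: choice of a cylinder.} Fix a small $s>0$, and then $\gamma>0$ much smaller than $s$. Apply Proposition~\ref{p:typical} with $s'=2s$ and with a fixed large ball $U$. There is $i\in I$ such that, with $\ell=2^{-i}$, at most $C\gamma s^{-1}\ell^{2-n}$ points of $X_i$ give exceptional pairs. For $y\in L$, write
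\[
 \mathcal C_\rho(y):=\{|z|<2\}\times B^{n-2}_\rho(y).
\]
By Chebyshev's inequality, Corollary~\ref{c:Z} and Step 1, we can choose $y=y_k$ in the unit ball of $L$ with the following properties, where $C_1$ does not depend on $s$.
\begin{enumerate}[label=(\arabic*)]
\item $X_i\cap\mathcal C_{4\ell}(y)$ has at most $C_1$ points, and none of them gives an exceptional pair.
\item The average of $g_k$ on $B^{n-2}_\ell(y)$ tends to $\theta$.
\item $\int_{\mathcal C_{5\ell}(y)}|\nabla_yu_k|^2=o(\Lambda)\,\ell^{n-2}$.
\item $E(\mathcal C_\ell(y)\cap\{\dist(\cdot,Z)>\ell\})\le C_1s\Lambda\,\ell^{n-2}$.
\end{enumerate}

\emph{Step 3: counting.} Along a subsequence, the points in (1) split into $N\le C_1$ groups. Distances within a group are $O(\ell)$, and distances between groups, divided by $\ell$, tend to infinity. Choose one point $(z_j,y_j)$ in each group. After extracting again, the maps rescaled around this point form a straight sequence. By (3) and \eqref{normalplane}, its plane is $L$.

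By (S1), for large $k$ the set $\mathcal C_\ell(y)\cap\{\dist(\cdot,Z)\le\ell\}$ is contained in the $N$ disjoint cylinders $\{|z-z_j|<2\ell\}\times B^{n-2}_\ell(y)$. By Corollary~\ref{c:one}, each of them carries energy
\[
 (\kappa_*+o(1))\,\log(\ell/\eps)\,|B_\ell^{n-2}| .
\]
Since $1-2s\le\log(\ell/\eps)/\Lambda\le1$, properties (2) and (4) yield $|\theta-N\kappa_*|\le Cs$. The constant does not depend on $s$, and $s$ is arbitrarily small. Hence $\theta/\kappa_*$ is an integer. \qed

\section{Stable equilibria in the Landau--de Gennes model}\label{s:LdG}

We now prove Theorem~\ref{th:LdG}. The potential is
\[
 f(Q)=\text{const}-\frac a2\tr Q^2-\frac b3\tr Q^3+\frac c4(\tr Q^2)^2,\qquad a,b,c>0,
\]
on symmetric traceless $3\times3$ matrices, normalized by $\min f=0$. By \cite[Subsection 3.1]{C1}, $\NN$ is a round projective plane and (H1), (H2) hold. Moreover $f\ge C^{-1}\dist^2(\cdot,\NN)$, and $Df(Q):Q>0$ outside the sphere that contains $\NN$.

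Identify $\Omega$ with the unit disk in $\mathbb C$. Let $q:=\lfloor\tau\Lambda\rfloor$, where $\tau>0$ is a small constant. Let $w\colon\overline\Omega\to\NN$ be the composition of $\omega(x):=(2x)^q$ with the inverse stereographic projection and the covering $S^2\to\NN$. The map $w$ is harmonic, and $|\nabla w|^2+|\nabla^2w|\le Cq^2$. Its energy density, divided by $q$, converges to a positive multiple of the length measure on $\{|x|=1/2\}$.

Up to a null Lagrangian and a constant factor, the Dirichlet energy of a map with stereographic coordinate $\omega$ is $\int(1+|\omega|^2)^{-2}|\bar\partial\omega|^2$. So, if a tangent field $\xi\in H^1_0$ corresponds to the variation $h$ of $\omega$, then
\begin{equation}\label{gap}
 \mathcal I_w(\xi)\ge C^{-1}\int\frac{|\bar\partial h|^2}{(1+|\omega|^2)^2}\ge e^{-Cq}\|\xi\|^2 .
\end{equation}
Here $\|\cdot\|$ is the $H^1$ norm, and we used $|\omega|\le2^q$ and $4\int|\bar\partial h|^2=\int|\nabla h|^2$.

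Now let $\xi\in H^1_0$ be any field with $\|\xi\|\le1$. Split it into its tangential and normal parts $\xi^\top,\xi^\perp$ along $w$, and put $\rho:=\dist(w+\xi,\NN)$. Writing $\NN$ locally as a graph over its tangent plane, we find
\[
 |\xi^\perp-\tfrac12A(\xi^\top,\xi^\top)|\le C(\rho+|\xi|^3),\qquad|\xi^\perp|\le C(\rho+|\xi|^2).
\]
The tangential part of $\nabla\xi^\perp$ is $O(q|\xi^\perp|)$, and the normal part of $\nabla\xi^\top$ is $A(\nabla w,\xi^\top)$. Integrating by parts the term that contains the latter, we get
\[
 \Big|\int\nabla\xi^\top\cdot\nabla\xi^\perp\Big|\le Cq^3\|\xi\|\,\|\xi^\perp\|_{L^2}.
\]
Since $\Delta w=\sum_iA(\partial_iw,\partial_iw)$ is normal, Sobolev's inequality and \eqref{gap} give
\begin{align*}
 E_\eps(w+\xi)-E_\eps(w)&=\int\frac12|\nabla\xi|^2-\Delta w\cdot\xi^\perp+\frac{f(w+\xi)}{\eps^2}\\
 &\ge\frac12\mathcal I_w(\xi^\top)+\frac12\|\nabla\xi^\perp\|_{L^2}^2+\frac{\|\rho\|^2_{L^2}}{C\eps^2}-Cq^3\big(\|\rho\|_{L^2}+\|\xi\|^3\big)\\
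 &\ge e^{-Cq}\|\xi\|^2-Cq^6\eps^2-Cq^3\|\xi\|^3 .
\end{align*}
If $\tau$ is small, then $e^{-Cq}\ge\eps^{1/4}$. So, for small $\eps$, the last expression is positive on the sphere $\|\xi\|=\eps^{1/2}$.

Hence the minimum of $E_\eps(w+\xi)$ over the ball $\|\xi\|\le\eps^{1/2}$ is attained in its interior, at a map $Q_\eps$. This map is a local minimizer, and so a stable solution of \eqref{EL}. It is uniformly bounded by the maximum principle. Finally, $\|Q_\eps-w\|\le\eps^{1/2}$ and $E_\eps(Q_\eps)\le E_\eps(w)\le Cq$. It follows that the energy densities of $Q_\eps$ and $w$ differ by $o(1)$ in $L^1$. This completes the proof. \qed

\end{document}
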